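# K-stability of smooth Fano hypersurfaces of degree at most seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth Fano hypersurface of degree 5, 6 or 7 is K-stable, in every dimension. We also prove that every smooth Fano hypersurface has stability threshold greater than 6/7, and that every smooth Fano double cover of projective space of dimension at least three is Kähler–Einstein.

## 1. Introduction

Let $X\subset\mathbb P^{n+1}$ be a smooth complex hypersurface of degree $3\le d\le n+1$, with Fano index $r=n+2-d$. A well-known conjecture [XZ, Problem 6] says that $X$ is K-stable. Equivalently, its stability threshold satisfies $\delta(X)>1$, and then $X$ is Kähler–Einstein.

Fujita [F] proved this for $r=1$. Abban and Zhuang [AZ1, AZ2] proved it for $r=2$ and for $n\ge r^3$. Cubics are due to Tian, Y. Liu–C. Xu and Y. Liu for $n\le4$, and to Kong–Shen–Zhao–Zhao and Pan–Wu in general (see [LX, §1.3]). The strongest result I know is that of K. Liu and H. Xu [LX], which covers

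- $d\le4$, for all $n$;
- $d=5$, for $n\le 11$;
- $d\ge6$, for $n\le 2d$.

For each $d\ge5$ this leaves infinitely many dimensions open.

**Theorem 1.** *Every smooth hypersurface $X\subset\mathbb P^{n+1}$ of degree $3\le d\le n+1$ satisfies*
$$\delta(X)>\min\Big\{1,\ \frac{6d}{7(d-1)}\Big\}.$$
*In particular, $X$ is K-stable if $d\le7$, and $\delta(X)>6/7$ always.*

This settles the conjecture for quintics, sextics and septics. I do not settle it for $d\ge8$ and $n>2d$. There the new result is the lower bound.

**Theorem 2.** *If $X\subset\mathbb P^{n+1}$, $n\ge2$, is smooth of degree $3\le d\le 2n+3$, then $(\mathbb P^{n+1},\frac12X)$ is K-stable.*

By the finite cover theorem of [LZ], every smooth Fano double cover of $\mathbb P^{n+1}$ is therefore Kähler–Einstein. This was known when the branch divisor is not Fano or is K-semistable [LZ, §5].

**Method.** Jin, Rubinstein and Tian [JRT] estimate expected vanishing orders by cutting the Okounkov body into pieces, taking their *sub-barycenters*, and comparing volume quantiles with those of a cone. Two of our steps resemble this idea. In §3 we cut the simplex of monomials into pieces and bound the vanishing order on each by a different linear function. This gives a quantitative K-semistability of projective space. A quantile comparison with the cone appears in Lemma 8.

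Compatible bases and flags through several points come from [AZ1]. The passage from $X$ to $\mathbb P^{n+1}$ in §5 refines the usual degeneration to the cone over $X$.

## 2. Conventions and quoted results

Put $N=n+2\ge4$, $R=\mathbb C[x_1,\dots,x_N]$, $X=\{f=0\}$, $f_i=\partial f/\partial x_i$ and $R_X=R/(f)$.

Valuations on graded domains are invariant under scaling. For a valuation $\nu$ on $T=\bigoplus T_M$, let $W_\nu(M)$ be the maximum of $\sum\nu(g_l)$ over bases $(g_l)$ of $T_M$. Bases compatible with the filtration of $\nu$ attain it. Any two filtrations have a common compatible basis. Put
$$S(\nu)=\lim_M \frac{W_\nu(M)}{M\dim T_M}.$$

If $\nu=c\operatorname{ord}_E$ and $\theta$ is a rational $p$-form, let $\nu(\theta)$ be $c$ times the order of $\theta$ in $\Omega^p(\log E)$. This is unchanged by finite field extensions.

Suppose $T=\bigoplus H^0(Y,MH)$, where $Y$ is Fano, $-K_Y\sim rH$ and $T_1\ne0$. Let $\Omega_T$ generate the canonical module, and let $\nu_0=\nu|_{\mathbb C(Y)}$. Then for some constant $\kappa$,
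$$\nu(g)=\nu_0(\operatorname{div}g)+\kappa\deg g,\quad S(\nu)=S(H;\nu_0)+\kappa,\quad \nu(\Omega_T)=A_Y(\nu_0)+r\kappa. \tag{2.1}$$

Besides the valuative criterion for K-stability, we use the following results.

**(Q1)** [LXZ, Thm 1.2], [BLZ]. If a log Fano pair has $\delta\le1$, then $\delta$ is computed by a divisor that induces a special test configuration.

**(Q2)** [LXZ, Thm 1.8], [LWX, Lemma 3.1]. If $\delta=\delta(X)\le1$, then $(X,\frac{1-\delta}m\Delta)$ is K-semistable for sufficiently divisible $m$ and general $\Delta\in|-mK_X|$. A special degeneration of a K-semistable pair with zero Futaki invariant is K-semistable.

**(Q3)** [MFK, Prop. 4.2]. Smooth hypersurfaces of degree $d\ge3$ are GIT stable. That is, $w(f)<\frac dN\sum w_i$ for every monomial valuation $w$ whose weights $w_i$ are not all equal.

**(Q4)** Let $\mathcal O$ be a two-dimensional regular local ring, essentially of finite type over $\mathbb C$, with $\mathcal O/\pi$ a discrete valuation ring. Let $\omega$ range over divisorial valuations nonnegative on $\mathcal O$, with log discrepancy $A(\omega)$.

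- (a) Inversion of adjunction: if $\Theta\in\mathcal O$ has order $k$ in $\mathcal O/\pi$, then $\omega(\Theta)\le k(A(\omega)-\omega(\pi))$.
- (b) Skoda's theorem [L]: if $\omega(g)+A(\omega)>2\omega(\mathfrak a)$ for all $\omega$, then $g\in\mathfrak a$.

**(Q5)** [MP, Thm 31.1]. Let $U$ be smooth and affine, with a smooth divisor $Z$. Let $W\to U$ be a log resolution that is an isomorphism off $Z$, and let $E$ be the reduced preimage of $Z$. Then $H^1(W,\Omega^p_W(\log E))=0$ for all $p$.

## 3. Sub-barycenter inequalities on projective space

In §§3–4, $w$ is a nontrivial $\mathbb Z$-valued divisorial valuation on $R$. We assume that its minimum on $R_1$ is $0$ and that $B=\operatorname{gr}_wR$ is finitely generated. Put
$$A(w)=w(dx_1\wedge\dots\wedge dx_N),\qquad \beta(w)=A(w)-NS(w).$$

Let $\mathcal B=\bigoplus_{\lambda\in\mathbb Z}\pi^{-\lambda}\{w\ge\lambda\}\subset R[\pi^{\pm1}]$ be the Rees algebra. The family $\mathcal P=\operatorname{Spec}\mathcal B\to\mathbb A^1$ has integral central fibre $P_0=\operatorname{Spec}B$. Write $\operatorname{ord}$ for the order along $P_0$.

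The function $\operatorname{ord}$ extends $w$, also on forms viewed as relative forms. Indeed, if $g_1,\dots,g_N$ are local coordinates along the divisor of $w$, the $d\log g_i$ are a basis for both lattices of forms. Hence $\pi^{-A(w)}dx_1\wedge\dots\wedge dx_N$ generates the relative canonical sheaf on the smooth locus. Call its restriction to $P_0$ $\Omega_B$.

Choose the $x_i$ compatible with $w$, and put
$$w_i=w(x_i),\qquad \bar w=\tfrac1N\textstyle\sum w_i,\qquad \xi_i=\pi^{-w_i}x_i.$$
Let $J$ be the Jacobian matrix of $\xi=(\xi_i)$ in relative local coordinates at the generic point of $P_0$. Let its elementary divisors be $\pi^{s_j}$, with $s_1\ge\dots\ge s_N\ge0$. Then $A(w)=N\bar w+\sum s_j$. With $h=N(S(w)-\bar w)$ we have
$$\beta(w)=\sum s_j-h,\qquad \operatorname{length}\big(\mathcal B_M/\mathbb C[\pi][\xi]_M\big)=(h+o(1))\frac{M^N}{N!}. \tag{3.1}$$
In particular $h\ge0$.

**Theorem 3.** *We have*
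$$\text{(i)}\ \ \beta(w)\ge\sum_j\frac{s_j}{j+1},\qquad\qquad \text{(ii)}\ \ \beta(w)\ge\frac38s_1+\frac12s_2-\frac18s_3 .$$

The order of vanishing along a smooth quadric gives equality in (i). The order along a twisted cubic in $\mathbb P^3$ gives equality in (ii).

*Proof.* Put $O=\mathbb C[[\pi]]$ and $k=O[1/\pi]$. Bars denote reduction modulo $\pi$.

**Step 1: coordinates from $N$ general points.** Near a dense smooth open set $U\subset P_0$, write $J=P\operatorname{diag}(\pi^{s_j})Q$ with $P,Q$ invertible. Choose general points $p_1,\dots,p_N\in U$. Lift them to $O$-points, with $\xi$-coordinates $z_1,\dots,z_N\in O^N$.

The functions $\bar\xi_i$ are linearly independent, so $\bar\xi(U)$ spans $\mathbb C^N$. Thus the $z_i$ form a basis of $O^N$. Also, for every $j$-element set $L\not\ni i$, the first $j$ rows of the matrix $(P(p_i)^{-1}\bar z_l)_{l\in L}$ are independent.

Define coordinates $y$ by $\xi=\sum y_lz_l$. Then $\bigwedge_{l\in L}\partial/\partial y_l$ is $\pi^{-s_1-\dots-s_j}$ times a regular polyvector that is nonzero at $p_i$. Contracting with $dy_1\wedge\dots\wedge dy_N$ gives
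$$\bigwedge_{l\notin L}dy_l=\pi^{s_{j+1}+\dots+s_N}\cdot(\text{a regular form, nonzero at }p_i). \tag{3.2}$$

Order the indices in any way as $l_1,\dots,l_N$ with $l_N=i$. We claim that $\widehat{\mathcal O}_{\mathcal P,p_i}=O[[\zeta_1,\dots,\zeta_N]]$ for coordinates centred at the chosen $O$-point such that
$$y_{l_j}=\pi^{s_j}\zeta_j+\phi_j(\zeta_{j+1},\dots,\zeta_N). \tag{3.3}$$
Suppose $\zeta_{j+1},\dots,\zeta_N$ have been found, and complete them to a coordinate system. By (3.2), the derivatives of $y_{l_j}$ in the remaining coordinates are divisible by $\pi^{s_j}$, and one of the quotients is a unit. Let $\phi_j$ be obtained from $y_{l_j}$ by setting those coordinates to zero. In characteristic zero, $\zeta_j=\pi^{-s_j}(y_{l_j}-\phi_j)$ is then a new coordinate.

For $I\ni i$, let $\mathcal O_{I,i}$ be the quotient of $\widehat{\mathcal O}_{\mathcal P,p_i}/(y_i-1,\ y_l:l\notin I)$ by its $\pi$-torsion. Let $|I|=j+1$. By (3.3), this is a power series ring over $O$ in $j$ variables. Moreover, each $y_l$ with $l\in I\setminus i$ is $\pi^{s_j}$ times a coordinate in it.

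**Step 2: a recursion.** Let $\mathcal L_I(M)$ consist of the forms of degree $M$ in $k[y_l:l\in I]$ that are integral in $\mathcal O_{I,i}$ for all $i\in I$. Let $\ell_I(M)$ be its length modulo the forms with coefficients in $O$. This length is zero if $|I|=1$. For $I=\{1,\dots,N\}$ it bounds the length in (3.1).

Setting $y_l=0$ maps $\mathcal L_I(M)$ to $\mathcal L_{I\setminus l}(M)$. Suppose all these restrictions of $G$ have coefficients in $O$. Modulo forms over $O$, we may then write $G=G'\prod_{l\in I}y_l$. The product has $\pi$-adic order $js_j$ in each $\mathcal O_{I,i}$, so $\pi^{js_j}G'\in\mathcal L_I(M-j-1)$. Hence
$$\ell_I(M)\le\ell_I(M-j-1)+js_j\binom{M-1}{j}+\sum_{l\in I}\ell_{I\setminus l}(M).$$
Let $h_j$ be the maximum over $|I|=j+1$ of $\limsup\,(j+1)!\,\ell_I(M)/M^{j+1}$. Summing the recursion gives
$$h_0=0,\qquad h_j\le h_{j-1}+\frac j{j+1}s_j,\qquad h\le h_{N-1}.$$
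This proves (i). It also reduces (ii) to the bound
$$h_3\le\tfrac58s_1+\tfrac12s_2+\tfrac98s_3. \tag{3.4}$$
For this we may take $I=\{1,2,3,4\}$.

**Step 3: bounds at $p_1$ and $p_2$.** In $\mathcal O_{I,1}$ we have
$$y_1=1,\quad y_2=\pi^{s_1}\zeta_1+\psi(\zeta_2,\zeta_3),\quad y_3=\pi^{s_2}\zeta_2+\phi(\zeta_3),\quad y_4=\pi^{s_3}\zeta_3 .$$
Here $\phi$ and $\psi$ vanish at $0$ and are divisible by $\pi^{s_3}$. If $s_2>s_3$, put $c_1=\pi^{-s_3}\phi'(0)$, and define $c_2$ likewise at $p_2$. If $s_2=s_3$, put $c_1=0$ and $c_2=1$.

We claim that $\bar c_1\ne\bar c_2$. Assume $s_2>s_3$, and let $\mathcal N_p$ be the plane spanned by the first two rows of $P(p)^{-1}$. It annihilates $d\bar\xi(T_pP_0)$, which contains $\bar\xi(p)$.

Suppose any two of these planes met nontrivially. Then they would all share a line or all lie in one 3-space. A common line would annihilate $\bar\xi(U)$, which is impossible. A common 3-space would give three independent linear combinations of the $\bar\xi_i$ whose ratios have zero derivative, which is also impossible. So $\mathcal N_{p_1}\cap\mathcal N_{p_2}=0$.

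Take nonzero $\alpha_1\in\mathcal N_{p_1}$ killing $\bar z_2$, and nonzero $\alpha_2\in\mathcal N_{p_2}$ killing $\bar z_1$. By generality they remain independent on the span of $\bar z_3,\bar z_4$. Since $s_2>s_3$, $\alpha_i$ kills the reduction of $\pi^{-s_3}\partial\xi/\partial\zeta_3$ at $p_i$. This says $\alpha_i(\bar z_4+\bar c_i\bar z_3)=0$, and the claim follows.

Put $q_i=y_3-c_iy_4$, so that $y_1,y_2,q_1,q_2$ are coordinates over $O$. The *initial part* of $G\in\mathcal L_I(M)$ is its part of lowest degree in $(q_1,q_2)$. Look at the terms of lowest degree in $(\zeta_2,\zeta_3)$ in $\mathcal O_{I,1}$ and in $\mathcal O_{I,2}$. They show that the coefficient of $y_1^{a_1}y_2^{a_2}q_1^{b_1}q_2^{b_2}$ in the initial part has pole order at most each of
$$\Phi_1=s_1a_2+s_2b_1+s_3b_2,\qquad \Phi_2=s_1a_1+s_2b_2+s_3b_1 .$$

**Step 4: a bound at $p_3$.** Let $\nu$ be the $\pi$-adic order on $\mathcal O_{I,3}$, where $y_3=1$. Then $\nu(q_1)=\nu(q_2)=0$. For $a=(a_1,a_2)$, let $\tau(a)$ be the maximum of $\nu$ over polynomials in $k(y_4)[y_1,y_2]$ with degree-lexicographic leading term $y_1^{a_1}y_2^{a_2}$.

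The sum $\sum_{|a|\le m}\tau(a)$ is the length of $\{\nu\ge0\}$ modulo the monomial lattice, in degree at most $m$, over the valuation ring of $k(y_4)$. It can therefore be computed using any order on the monomials. Use the lexicographic order, and (3.3) with $(l_1,l_2,l_3)=(1,2,4)$. A polynomial with lexicographic leading term $y_1^{a_1}y_2^{a_2}$ has coefficient $\pi^{s_1a_1+s_2a_2}$ at $\zeta_1^{a_1}\zeta_2^{a_2}$. Hence
$$\sum_{|a|\le m}\tau(a)\le\sum_{|a|\le m}(s_1a_1+s_2a_2)\quad\text{for all }m. \tag{3.5}$$

**Step 5: sub-barycenters.** Cut the simplex of exponents into three pieces:
$$\Delta_0=\{a_1\le b_1,\ a_2\le b_2\},\qquad \Delta_1=\{a_1-b_1>0,\ a_1-b_1\ge a_2-b_2\},$$
and the remainder $\Delta_2$. Replace the monomials in $\Delta_0$ by the forms $(y_1q_1)^{a_1}(y_2q_2)^{a_2}y_3^{m'}y_4^m$, which have the same $O$-span.

Order this basis by increasing degree in $(q_1,q_2)$. Within each degree, put $\Delta_1\cup\Delta_2$ first, and then $\Delta_0$ by decreasing $a_1$. The length $\ell_I(M)$ is the sum, over basis elements, of the largest pole order that can occur there as the first nonzero coefficient of some $G\in\mathcal L_I(M)$.

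On $\Delta_1$ and $\Delta_2$, use the bounds $\Phi_1$ and $\Phi_2$ respectively. On $\Delta_0$, the degree-lexicographic leading coefficient of $G|_{y_3=1}$ is $q_1^{a_1}q_2^{a_2}g(y_4)$, with $\nu(g)\ge-\tau(a)$. So the pole order is at most $\tau(a)+s_3m$.

For given $a$, the number of values of $m$ is $(M-2|a|+1)_+$, which is nonincreasing in $|a|$. By (3.5) and partial summation, the total over $\Delta_0$ is at most the sum of
$$\Phi_0=s_1a_1+s_2a_2+s_3(b_1-a_1).$$

It remains to evaluate each $\Phi_i$ at the barycenter of $\Delta_i$ and weight by volume. If $a_1,a_2,b_1,b_2$ are independent standard exponential variables, this gives
$$h_3\le\sum_i\mathbb E[\Phi_i;\Delta_i].$$
The difference $a_i-b_i$ has density $\frac12e^{-|x|}$. It is independent of $\min(a_i,b_i)$, which has mean $\frac12$. So $\Delta_0,\Delta_1,\Delta_2$ have probabilities $\frac14,\frac38,\frac38$, and
$$\mathbb E[(a_2,b_1,b_2);\Delta_1]=\big(\tfrac14,\tfrac3{16},\tfrac7{16}\big),\qquad \mathbb E[(a_1,a_2,b_1-a_1);\Delta_0]=\big(\tfrac18,\tfrac18,\tfrac14\big).$$
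The piece $\Delta_2$ is symmetric to $\Delta_1$. Adding the three contributions gives (3.4). ∎

**Corollary 4.** *We have $\beta(w)\ge0$. If $\beta(w)=0$, then $w(f)<dS(w)$.*

*Proof.* If $\beta(w)=0$, all $s_j$ vanish, so the $\bar\xi_i$ are algebraically independent. Then $w$ is monomial, $S(w)=\bar w$, and (Q3) applies. ∎

## 4. The Jacobian ideal

Put
$$b=\min_i\big(w_i+w(f_i)\big),\qquad t=w(f)-b,\qquad \Lambda=(d-1)S(w)+\bar w-b .$$
The elements $F=\pi^{-w(f)}f$ and $F_i=\pi^{w_i-b}f_i$ lie in $\mathcal B$, and some $F_i$ has order zero. We have $\partial F/\partial\xi_i=\pi^{-t}F_i$, while $\partial/\partial\xi_i$ has order at least $-s_1$. Thus
$$t\le s_1,\qquad t-\Lambda=w(f)-dS(w)+h/N, \tag{4.1}$$
the second formula being immediate from the definitions. Let $\mathfrak a=(F_1,\dots,F_N)\subset\mathcal B$.

**Lemma 5.** *There are a $\mathbb C[\pi]$-basis $(G_l)$ of $\mathcal B_M$ and integers $c_l\ge0$ with*
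$$\pi^{c_l}G_l\in\mathfrak a^{M/(d-1)-O(1)},\qquad \sum c_l=\Big(\frac{\Lambda}{d-1}+o(1)\Big)M\dim R_M .$$
*In particular $\Lambda\ge0$.*

*Proof.* Since $X$ is smooth, $R$ is free over $\mathbb C[f_1,\dots,f_N]$, with a finite homogeneous basis $(g_j)$. Consider the products
$$F_1^{\alpha_1}\cdots F_N^{\alpha_N}g_j=\pi^{-\sum\alpha_i(b-w_i)}f_1^{\alpha_1}\cdots f_N^{\alpha_N}g_j$$
of degree $M$. They have $|\alpha|=M/(d-1)-O(1)$. By symmetry in the $\alpha_i$, they span a submodule of $\mathcal B_M$ of colength $W_w(M)-(b-\bar w)\sum_{\alpha,j}|\alpha|$. Apply the Smith normal form to this submodule. ∎

**Proof of Theorem 2.** Suppose the pair is not K-stable. By (Q1), some $w$ as in §3 satisfies
$$0\ge A(w)-\tfrac12w(f)-(N-\tfrac d2)S(w)=\beta(w)-\tfrac12\big(w(f)-dS(w)\big).$$
By (4.1) and Lemma 5, the right side is at least $(\beta(w)-s_1/2)+h/(2N)$. Both terms are nonnegative, so both vanish. Then (3.1) gives $\sum s_j=s_1/2$, so $\beta(w)=0$. Hence $w(f)\ge dS(w)$, contradicting Corollary 4. ∎

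## 5. Extending an optimal destabilizer

From now on $3\le d\le n+1$, and we assume $\delta=\delta(X)\le1$. Let $v$ be the valuation on $R_X$ given by the divisor in (Q1), with $\kappa=0$ in (2.1). Let $A$ be its log discrepancy and $S=S(v)$. Thus $A=\delta rS$.

Let $Y$ be the central fibre of the special test configuration. The hyperplane class extends to a $\mathbb Q$-Cartier Weil divisor on the total space. Its divisorial powers are Cohen–Macaulay [KM, Cor. 5.25]. By Kawamata–Viehweg vanishing,
$$C:=\operatorname{gr}_vR_X=\bigoplus_M H^0(Y,MH_Y).$$
In particular $C$ is normal and finitely generated.

**Lemma 6.** *If a divisorial valuation $\gamma$ of $\operatorname{Frac}C$ is nonnegative on $C_1$, then $\gamma(\Omega_C)\ge\delta rS(\gamma)$.*

*Proof.* Let $g$ be a general form of degree $mr$. Then $v(g)=0$, so the test configuration has zero Futaki invariant for the pair in (Q2). Hence $(Y,\frac{1-\delta}m\operatorname{div}\bar g)$ is K-semistable. By (2.1),
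$$\gamma(\Omega_C)-\tfrac{1-\delta}m\gamma(\bar g)-\delta rS(\gamma)\ge0,$$
since the terms in $\kappa$ cancel. As $\bar g$ has weight zero, it is a polynomial in elements of $C_1$. So $\gamma(\bar g)\ge0$. ∎

Fix a nonzero constant vector field $\partial$ on $\mathbb C^N$. For $u\in\mathbb Q$ put
$$w_u(G)=\min_{j\ge0}\big(v(\partial^jG|_X)+ju\big).$$
This is the restriction of a Gauss valuation along $R\hookrightarrow R_X[z]$, $G\mapsto G(x+z\partial)$. So $B=\operatorname{gr}_{w_u}R$ embeds in $C[z]$. It is stable under $D=\partial/\partial z$, a locally nilpotent derivation of degree $-1$. Let $\epsilon:B\to C$ set $z=0$. Call $u$ *good* if $\epsilon$ is surjective.

Fix finitely many bihomogeneous generators of $C$. Then $u$ is good exactly when each generator is the initial form of some $G|_X$, with $G$ homogeneous, such that
$$v(\partial^jG|_X)+ju\ge v(G|_X)\quad\text{for all }j\ge1. \tag{5.1}$$
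If $u$ is good, then $\epsilon$ is bijective in degrees less than $d$, by dimension. So $w_u=v$ in those degrees, and in particular $u\ge0$. Since $v$ takes finitely many values in each degree, there is a least good $u$, and it is rational.

Fix this least $u$ and put $w=w_u$. Rescale $v$ so that $u$ and $w(f)/d$ are integers. Put $e=w(f)-dS$.

**Lemma 7.** *The following hold.*

1. *$B/(\bar f)=C$, and $B$ is normal and finitely generated.*
2. *$w(f)=u+v(\partial f)$, $A(w)=A+w(f)$ and $NS(w)=(N-1)S+w(f)/d$.*
3. *$0\le rS-A=(1-\frac1d)e-\beta(w)$, and $e>0$.*
4. *The rational vector field $\eta=D/D\bar f$ has a pole along some prime divisor $\Gamma\subset P_0$. Every such $\Gamma$ is a cone not contained in $\{\bar f=0\}$.*

*Proof.* (1) We have $\epsilon(\bar f)=0$, and $B/(\bar f)$ has the same Hilbert function as $C$. Finite generation and normality lift from this quotient to the graded domain $B$. So §§3–4 apply to $w$.

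(2) As $0\ne\bar f\in zC[z]$, we have $D\bar f\ne0$. It has degree $d-1$, so $\epsilon(D\bar f)\neq0$. This gives the first formula.

The form $dx_1\wedge\dots\wedge dx_N$ pulls back to a constant multiple of $\partial f\,dz\wedge\Omega_{R_X}$, which gives the second. The third follows from
$$W_w(M)=W_w(M-d)+w(f)\dim R_{M-d}+W_v(M).$$

(3) The identity follows from (2). If $e\le0$, it forces $e=\beta(w)=0$. Then $w(f)=dS(w)$ by (2), contradicting Corollary 4.

(4) Suppose $\eta$ has no pole. By normality it is a derivation of $B$. It has degree $-d$ and satisfies $\eta\bar f=1$. If $g$ is a bihomogeneous lift of a generator of $C$, then
$$\sum_j(-\bar f)^j\eta^j(g)/j!$$
is a bihomogeneous lift killed by $D$. For such lifts all the inequalities (5.1) are strict. This contradicts the minimality of $u$.

Finally, any pole divisor is a component of $\{D\bar f=0\}$, and $\epsilon(D\bar f)\neq0$. ∎

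## 6. The case $N\le2d$

K-stability in this range is contained in [LX]. We include a short independent proof, so that Theorem 1 does not rely on that paper.

Since $X$ is smooth, we may assume $v(f_1)=0$. Take $\partial=\partial/\partial x_1$, and let $\Gamma$ be a pole divisor of $\eta$. Put $m=w(f)/d$ and $\chi=\pi^{-m}x$, so that $F=f(\chi)$. Since $e>0$, we have $m>S$, and therefore
$$c:=A(w)-Nm=A-rm<0.$$

Let $\mathcal U\subset\mathcal P$ be an affine neighbourhood of the generic point of $\Gamma$ that is smooth over $\mathbb A^1$ and on which $F$ is a unit. Take a log resolution $\mathcal W\to\mathcal U$, an isomorphism off $P_0$, that makes the fractional ideal $(\chi_1,\dots,\chi_N)$ invertible. Let $E$ be the reduced preimage of $P_0$.

Locally $\chi=\rho\chi'$, where $\chi'$ is regular and nowhere zero and $\rho$ is a unit off $E$. Since $\rho^{-d}=f(\chi')/F$, the function $\rho^{-1}$ is regular. Since $X$ is smooth, the open sets $\mathcal W_i=\{f_i(\chi')\ne0\}$ cover $\mathcal W$. Put
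$$\theta_i=\frac{\iota_{\partial/\partial\chi_i}(d\chi_1\wedge\dots\wedge d\chi_N)}{f_i(\chi)}\wedge\frac{d\pi}\pi .$$
On $\mathcal W_i\cap\mathcal W_j$,
$$\theta_i-\theta_j=\pm\frac{dF\wedge\bigwedge_{l\ne i,j}d\chi_l}{f_i(\chi)f_j(\chi)}\wedge\frac{d\pi}\pi\ \in\ \rho^{N-2d}\,\Omega^N(\log E)\subset\Omega^N(\log E).$$
By (Q5), there is a regular form $\theta$ on $\mathcal U\setminus P_0$ such that each $\theta-\theta_i$ is logarithmic on $\mathcal W_i$.

The generic point of $P_0$ lies in $\mathcal W_1$. There $\pi^{-c}\theta_1$ is logarithmic, with reduction $\iota_\eta\Omega_B\wedge d\pi/\pi$. Since $c<0$, the same holds for $\pi^{-c}\theta$. This form is regular off $P_0$, so it is a section of $\Omega^N_{\mathcal U}(\log P_0)$ on all of $\mathcal U$.

Hence $\eta$ is regular along $\Gamma$, a contradiction. So $\delta(X)>1$ when $N\le2d$.

## 7. The case $N>2d$

Choose the $x_i$ compatible with $v$, numbered so that $v(x_i)+v(f_i)$ is least for $i=1$. Take $\partial=\partial/\partial x_1$. Since $w=v$ in degrees less than $d$, in the notation of §4 we have $t=u-w_1$ and $\bar F_1=D\bar f$. By (4.1) and Lemma 7,
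$$N(t-\Lambda)=(N-1)e+h>0. \tag{7.1}$$
So $t>0$. Hence $D$ kills $B_1$, that is, $B_1=C_1$ inside $C[z]$.

**Lemma 8.** *Some pole divisor $\Gamma$ of $\eta$ satisfies $S(\operatorname{ord}_\Gamma)\le1/N$.*

*Proof.* The quantiles of $\deg_z$ on $B_M$ are dominated by those of a cone. Indeed, in a compatible basis, the number of elements with $\deg_z\ge j$ is the rank of $D^j$, which is at most $\dim R_{M-j}$. Summing over $j\ge1$, such a basis satisfies
$$\sum\deg_z g_l\le\frac MN\dim R_M. \tag{7.2}$$
Let $K=\operatorname{Frac}(\ker D)$. Localizing $B$ at the nonzero elements of $\ker D$ gives a polynomial ring $K[y]$ with $Dy=1$.

*Case 1: $\deg_z\bar f\ge2$.* An irreducible factor of $D\bar f$ in $K[y]$ defines a pole divisor $\Gamma$ with $\operatorname{ord}_\Gamma\le\deg_z$. Apply (7.2) to a basis compatible with both filtrations.

*Case 2: $\deg_z\bar f=1$.* Put $p=D\bar f\in\ker D$. Then $B[1/p]=C[1/p][\bar f]$, $K=\operatorname{Frac}C$ and $\eta=\partial/\partial\bar f$.

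The ratio $\Omega_B/(\Omega_C\wedge d\bar f)$ is a unit of this polynomial ring, so it lies in $K$. Taking the residue along $\bar f=0$ shows that it is constant.

Let $\Gamma$ be any pole divisor, and put $\gamma=\operatorname{ord}_\Gamma$ and $\gamma'=\gamma|_K$. Since $\gamma(p)>0$, the valuation $\gamma'$ is nontrivial, hence divisorial. So the residue field extension is transcendental, and $\gamma$ is the Gauss valuation of a disc. Explicitly, there are $\varphi$ in a finite valued extension of $K$ and $\varrho\in\mathbb Q$ with
$$\gamma\Big(\sum g_j(\bar f-\varphi)^j\Big)=\min_j\big(\gamma'(g_j)+j\varrho\big).$$
Since $\gamma(\bar f)=0$, we have $\gamma'(\varphi)\ge0$. Since $\eta$ lowers $\gamma$ by at most $\varrho$ and has a pole, we have $\varrho\ge1$. Moreover
$$1=\gamma(\Omega_B)=\gamma'(\Omega_C)+\varrho.$$
As $\gamma'\ge0$ on $C_1=B_1$, Lemma 6 gives $\delta rS(\gamma')\le1-\varrho\le0$. Because $\delta r\le N-1$, it follows that
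$$(N-1)S(\gamma')\le1-\varrho .$$

Let $\gamma''$ be the Gauss extension of $\gamma'$ to $K[\bar f]$ with $\gamma''(\bar f)=0$. Then $\gamma\le\gamma''+\varrho\deg_z$. A basis compatible with $\gamma$ and $\deg_z$ gives, by (7.2),
$$NS(\gamma)\le NS(\gamma'')+\varrho.$$
Next, $\gamma''(\bar f^jg)\le\gamma'(\epsilon(g))$. A basis compatible with $\gamma''$ and the $\bar f$-adic filtration therefore gives $W_{\gamma''}(M)\le\sum_jW_{\gamma'}(M-jd)$. Hence
$$NS(\gamma'')\le(N-1)S(\gamma').$$
The last three displayed inequalities give $NS(\gamma)\le1$. ∎

**Lemma 9.** *We have $2(t-\Lambda)\le s_1+s_2$.*

*Proof.* Let $\mathcal O$ be the local ring of $\mathcal P$ at the generic point of the divisor $\Gamma$ from Lemma 8. It is regular of dimension two, because $B$ is normal.

Apply (Q4a) to $\Theta=\prod G_l$, with the $G_l$ from Lemma 5. The order of $\Theta$ in $\mathcal O/\pi$ is at most $W_{\operatorname{ord}_\Gamma}(M)$. Dividing by $M\dim R_M$ and letting $M\to\infty$, we obtain, for every $\omega$,
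$$\omega(\mathfrak a)\le\Lambda\,\omega(\pi)+\frac{d-1}N\big(A(\omega)-\omega(\pi)\big).$$

Put $c=\lfloor2\Lambda\rfloor\ge0$. The numbers $\omega(\pi)$ and $A(\omega)-\omega(\pi)$ are nonnegative and not both zero. Since $2\Lambda<c+1$ and $2(d-1)<N$, we get $2\omega(\mathfrak a)<\omega(\pi^c)+A(\omega)$. By (Q4b),
$$\pi^c=\sum g_iF_i\quad\text{with }g_i\in\mathcal O .$$

The vector field $\tilde\eta=\pi^tF_1^{-1}\partial/\partial\xi_1$ reduces to $\eta$. For $G\in\mathcal B$, the Jacobian $\partial(F,G)/\partial(\xi_i,\xi_1)$ has order at least $-s_1-s_2$. Multiplying it by $\pi^{2t}/F_1$ gives
$$\operatorname{ord}\big(F_i\,\tilde\eta G-\pi^t\,\partial G/\partial\xi_i\big)\ge2t-s_1-s_2 .$$

Suppose $2t-s_1-s_2>c$. Multiply by $\pi^{-c}g_i$ and sum over $i$. Then $\tilde\eta G$ differs by an element of positive order from
$$\pi^{t-c}\sum g_i\,\partial G/\partial\xi_i\in\mathcal O[1/\pi].$$
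This element therefore has nonnegative order, so it lies in $\mathcal O$. Thus $\eta\bar G$ is regular along $\Gamma$ for every $G$, a contradiction. So $2t-s_1-s_2\le c\le2\Lambda$. ∎

**End of the proof of Theorem 1.** Lemma 7(3) gives $\beta(w)<e$. So (3.1) gives $h>s_1+s_2-e$. By Lemma 9 and (7.1),
$$\tfrac N2(s_1+s_2)\ge(N-1)e+h>(N-2)e+s_1+s_2 .$$
Hence $e<(s_1+s_2)/2$.

Put $d'=\max(d,7)$. Add inequalities (i) and (ii) of Theorem 3 with weights $1-4/d'$ and $4/d'$. The coefficient of $s_3$ is $\frac14-\frac3{2d'}>0$, so
$$\beta(w)\ge\frac{d'-1}{2d'}(s_1+s_2)-\frac{d'-7}{6d'}\,s_2 .$$
By Lemma 7(3),
$$0\le rS-A<\frac{d'-7}{6d'}\,s_2 .$$
For $d\le7$ this is impossible, so $\delta(X)>1$.

Now let $d\ge8$. Some $f_i$ has $v(f_i)=0$, so $b\le\max w_i\le N\bar w$. Thus
$$s_1+s_2\le A(w)-N\bar w=A+t+b-N\bar w\le A+s_1 .$$
So $s_2\le A$, and $rS<\frac{7(d-1)}{6d}A$. This says $\delta(X)>\frac{6d}{7(d-1)}$. ∎
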